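\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}\newcommand{\one}{\mathbf 1}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\bf proof:} }
\newcommand{\done}{$\Box$\smallskip}

\begin{document}

\centerline{\LARGE\bf Doubled Vertices and the Exponent}
\smallskip
\centerline{\LARGE\bf of a Semisimple Hopf Algebra}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

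In \cite{K} Kashina asks whether the identity $g^{|G|}=1$ of finite group theory
extends to a semisimple Hopf algebra $H$. The {\em exponent} of $H$ is the least
$n\geq1$ such that $h_{(1)}\cdots h_{(n)}=\varepsilon(h)1$ for all $h\in H$, and
her conjecture is that $\exp H$ divides $\dim H$. Etingof and Gelaki \cite{EG3}
proved that it divides $(\dim H)^3$, which is the best general bound we know of
in the literature. The two numbers have the same prime divisors \cite{KSZ}.
Following work of Natale \cite{N}, Li \cite{L} has recently proved the conjecture
for group-theoretical Hopf algebras. We prove

\begin{thm}\label{main}
If $H$ is a semisimple Hopf algebra over a field of characteristic zero, then
$\exp H$ divides $2\dim H$.
\end{thm}

This settles Kashina's conjecture at every odd prime, and settles it completely
for Hopf algebras of odd dimension. In even dimension we fall short of the
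conjecture by a single factor of $2$.

The method grows out of Yetter's treatment \cite{Y} of the Barrett-Crane vertex.
There a vertex is doubled by its mirror image, and the result extends to a
family of $n$-vertices which absorb braidings. We use both features to obtain
$p$-adic estimates. The steps are

\begin{enumerate}
\item to bound the link invariants of the Drinfeld double $D(H)$ $p$-adically,
\item to pass, by means of doubled vertices and $n$-vertices, from links to a
multiplicative norm on $H$-linear maps,
\item to estimate sharply the cost of averaging with a doubled vertex, and
\item to differentiate the braiding along an arithmetic derivation, which
detects the orders of roots of unity.
\end{enumerate}

The norms take the place of a Hopf order, which need not exist \cite{CM}. The
averaging in the last step is a quantitative form of the rigidity arguments of
\c Stefan \cite{St} and Ocneanu (cf. \cite{ENO}). The derivation is Fontaine's
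\cite{F}.

\section{Link Invariants via Pluriharmonic Norms}

Put $d=\dim H$. Counterexamples of dimension $d$ would form a constructible set
defined over $\mathbb Q$, so we may suppose $H$ defined over $\Qb$. Fix a prime
$p$ and an absolute value on $\Qb$ with $|p|=1/p$.

The antipode is an involution \cite{LR}, and the $D(H)$-modules form a modular
category of global dimension $d^2$, whose trace is the ordinary trace
\cite{EG1}. Write $\sigma_{U,V}$ for its braiding and $\theta$ for its twist. The
map $\sigma_{U,V}$ is natural in $V$ for all $H$-linear maps. By
\cite[Theorem 2.5]{EG3}, $\exp H$ is both the order of $\theta$ and the order of
the double braiding $\sigma_{V,U}\sigma_{U,V}$.

We need one result from the theory of harmonic maps to buildings
\cite{GS}, \cite{Ey}.

\begin{thm}\label{harm}
Let $F$ be a finite extension of $\mathbb Q_p$. To each $F$-local system $V$ of
rank $r$ on a smooth complex projective variety $X$ is attached a multivalued
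holomorphic $1$-form $\{\lambda_1,\ldots,\lambda_r\}$. Its power sums
$s_k(V)\in H^0(X,S^k\Omega^1_X)$ are additive under direct sums and commute with
pull-back along morphisms of smooth projective varieties. They vanish for all
$k\geq1$ if and only if the semisimplification of $V$ has bounded monodromy.
\end{thm}

The $\lambda_j$ are the roots of the characteristic polynomial of a
pluriharmonic norm on the semisimplification. For this polynomial and its
compatibility with pull-back see \cite{BBT}, and for independence of the norm
see \cite[Theorems B and C]{DM}. Semisimplicity is preserved by pull-back
\cite{Si}.

The idea of applying non-abelian Hodge theory to all the braid group
representations of a category at once is due to Godfard \cite{Go}. The next
lemma is a holomorphic counterpart of the contractibility of Ran's space
\cite{BD}.

\begin{lemma}\label{ran}
Let $\Omega\subset\mathbb C$ be a domain, and let $q_n$ be symmetric holomorphic
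functions on $\Omega^n$ with $q_1=0$ and
$q_n(z_1,z_1,z_3,\ldots,z_n)=q_{n-1}(z_1,z_3,\ldots,z_n)$. Then every $q_n$
vanishes.
\end{lemma}

\pf Fix $z_0\in\Omega$ and $r,e\geq1$. Let $P_n$ be the term of degree $e$ in the
Taylor series of $q_n$ at $(z_0,\ldots,z_0)$. For $n=r(e+1)+1$, evaluate $P_n$ at
$m_1$ copies of $t_1$, \ldots, $m_r$ copies of $t_r$, and zeros. Writing $P_n$ in
power sums shows that the result is a polynomial in the $m_i$ of degree at most
$e$, without constant term. On the grid $1\leq m_i\leq e+1$ it has the constant
value $P_{r+1}(0,t_1,\ldots,t_r)$, so this value is zero. Hence
$q_{r+1}(z_0,z_1,\ldots,z_r)=q_1(z_0)=0$. \done

\begin{propo}\label{links}
The evaluation of a framed link colored by $D(H)$-modules has absolute value at
most $1$.
\end{propo}

\pf Fix simple modules $A$ and $E$. For each tuple ${\bf Z}=(Z_1,\ldots,Z_n)$ of
simple modules,
${\rm Hom}(E,A\otimes Z_1\otimes\cdots\otimes Z_n)$ defines a local system
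$V_{\bf Z}$ on the space of distinct points $(x,z_1,\ldots,z_n)$ of $\mathbb C$.
All of these are defined over one finite extension of $\mathbb Q_p$.

By Selberg's lemma there is a finite Galois cover of the configuration space on
which every $V_{\bf Z}$ has torsion-free monodromy. Let $M^+$ be the larger space
in which one coincidence $z_i=z_j$ is allowed, and let $U^+$ be its
normalization in the cover. Locally $U^+$ is given by $z_i-z_j=t^e$, so it is
smooth and the vector field $\partial_x$ lifts to it. Let $X$ be a smooth
projective compactification of $U^+$.

A small loop around a divisor of $X$ maps to the braid of a meromorphic arc,
which is a product of powers of full twists on nested or disjoint bunches of
strands. These twists commute and act with finite order. The loop therefore acts
trivially, and $V_{\bf Z}$ extends to $X$.

Consider the holomorphic function $s_k(V_{\bf Z})(\partial_x)$ on $U^+$. Apply
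Theorem \ref{harm} to the completions of the curves lying over a line
$z={\rm const}$, and to their common covers. We find that the value of the
function depends only on $x$ and on the local system induced on the punctured
line. When $z_1=z_2$, that local system is the one belonging to
$(Z_1\otimes Z_2,Z_3,\ldots,Z_n)$. Thus the function descends to $M^+$, and by
Hartogs' theorem it extends to a holomorphic function $q_{\bf Z}$ on
$\{x\neq z_1,\ldots,z_n\}$.

Put $w_{\bf Z}=\prod_i(\dim Z_i/d^2)$. The element $\sum_Z(\dim Z/d^2)Z$ of the
fusion algebra is idempotent, so for fixed $x$ the functions
$q_n=\sum w_{\bf Z}q_{\bf Z}$ satisfy the recursion of Lemma \ref{ran}. Also
$q_1=0$, since for $n=1$ the monodromy is finite. Therefore
\[
\sum_{\bf Z}w_{\bf Z}\sum_j\lambda_{{\bf Z},j}(\partial_x)^k=0
\qquad\mbox{for all }k\geq1 .
\]
The weights are positive, so every $\lambda_{{\bf Z},j}(\partial_x)$ vanishes. Any
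of the points may play the part of $x$, and hence all the forms vanish.

By Theorem \ref{harm}, every eigenvalue of a pure braid has absolute value $1$.
The same follows for every color-preserving braid, since some power of it is
pure. Finally, a link with simple colors is the closure of such a braid $\beta$,
and its evaluation is a root of unity times
$\sum_E\dim E\cdot\tr(\beta|V_{\bf Z})$. \done

\section{Vertices and Norms}

Choose one $D(H)$-module in each isomorphism class, and call these modules and
their duals {\em colors}. An {\em object} will be a finite formal direct sum of
words in the colors, with juxtaposition denoting tensor product. On these
objects we have three categories
\[
\cB\subset\cC\subset\cV ,
\]
whose morphisms are the $D(H)$-linear, the $H$-linear, and all linear maps. We
keep these names after extending scalars. By {\em bending} we mean moving
tensorands between source and target by duality maps on the left. A
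{\em network} is a ribbon graph with coupons in $\cB$, and a {\em tangle} is a
network without coupons. All norms are ultrametric, and a matrix of morphisms
has the largest of the norms of its entries.

If $b_i$ is a basis of $\cB(\one,W)$ and $b^i$ is the dual basis of $\cB(W,\one)$,
we call $\sum b_i\otimes b^i$ a {\em doubled vertex}. It is the analogue of the
normalized $3$-vertex of \cite{Y}.

\begin{propo}\label{coarse}
There are an algebraically closed, spherically complete valued field
$K\supset\Qb$ with $|K^\times|=\mathbb R_{>0}$, a constant $M$, and norms $N$ on
the morphism spaces of $\cB$ over $K$, with the following properties.
\begin{enumerate}
\item A network with coupons $f_1,\ldots,f_k$ has norm at most
$M^{k+1}\prod N(f_i)$.
\item For each $f$ there is a $g$ with $N(g)\leq M^2$ and $|\tr(gf)|=N(f)$.
\end{enumerate}
\end{propo}

\pf For each word $W$ let $r_W=\dim\cB(\one,W)$. Let $\cR$ be the tensor product
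of the coordinate rings of the groups $GL(r_W)$. Over this domain we have a
generic basis $e_{W,i}$ of $\cB(\one,W)$, with dual basis $e_W^i$. Call a network
{\em generic} if its coupons are among these. Let $\cR_0$ be the span, over the
valuation ring of $\Qb$, of the elements $(p^2d)^k\langle\Gamma\rangle$, where
$\Gamma$ is a closed generic network with $k$ coupons. It is a subring of $\cR$.

We claim that $1/p\notin\cR_0$. The Haar functional $\int:\cR\to\Qb$ kills
$\langle\Gamma\rangle$ unless, for each $W$, there are equally many coupons
$e_{W,i}$ and $e_W^j$, say $m_W$ of each. In that case, by the formula of
Collins and \'Sniady \cite{CS}, $\int\langle\Gamma\rangle$ is a sum of networks in
which the coupons have been paired off into doubled vertices. Each coefficient
is a product over $W$ of values of
\[
\frac1{m!^2}\sum_\lambda\frac{\chi_\lambda(1)^2}{s_\lambda(1^r)}\,\chi_\lambda
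\qquad(m=m_W,\ r=r_W),
\]
where $\lambda$ runs over partitions of $m$ with at most $r$ rows. Since
$s_\lambda(1^r)$ is a positive integer not exceeding $(m+1)^{r^2}$, such a value
has absolute value at most $p^{2m}(m+1)^{r^2}$.

An isotopy brings the two halves of a doubled vertex together. They then form
the projection of $W$ onto its invariants, which by modularity is
$d^{-2}\sum_Z\dim Z\cdot(\mbox{meridian colored }Z)$. So Proposition \ref{links}
gives
\[
\Big|\int(p^2d)^k\langle\Gamma\rangle\Big|\leq\prod_Wp^{-2m_W}(m_W+1)^{r_W^2}.
\]
This is bounded when $W$ is confined to a finite set. If $1/p$ lay in $\cR_0$,
all its powers would be expressed using one finite set of words, yet
$\int p^{-j}=p^{-j}$ is unbounded. The claim follows.

By Chevalley's theorem, $\cR_0$ lies in a valuation ring $Q$ in which $p$ is not
a unit. Localize $Q$ at $\sqrt{pQ}$ and divide by $\bigcap p^jQ$. This gives a
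homomorphism $\varphi$ from $\cR_1=\cR_0[1/p]$ to a field with an absolute value
extending that of $\Qb$, such that $|\varphi(\cR_0)|\leq1$. Enlarge that field to
a $K$ as in the statement.

Let $\cB_1(U,U')$ be the $\cR_1$-span of the generic basis obtained by bending.
The coordinates of a generic network are values of closed generic networks with
one more coupon. Hence $\cB_1$ is a ribbon subcategory of $\cB\otimes\cR$
containing all generic networks. For simple $Z$, bending $e_{Z^*W,i}$ and
$e^i_{Z^*W}$ gives inclusions and, up to the factor $\dim Z$, projections which
decompose $W$ in $\cB_1$. So $\cB_1$ has the fusion rules of $\cB$. Its
associator, braiding and twist define a map from ${\rm Spec}\,\cR_1$ to the
variety of such structure constants, and the generic point lands in the gauge
orbit of $\cB$.

That orbit is closed. Indeed, by Ocneanu rigidity
\cite[Theorems 2.27 and 2.28]{ENO} the orbits of associators are open, hence
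closed. An associator admits finitely many braidings, because the center has
finitely many simple objects, and each braiding admits finitely many twists. So
the orbits above a given orbit of associators all have the same dimension, and
none lies in the boundary of another.

Consequently $\cB_1\otimes_\varphi K$ is ribbon equivalent to $\cB$ over $K$. We
identify the two, relabelling colors if necessary. Let $N$ be the largest
absolute value of a coordinate, and put $M=|p^2d|^{-1}$. The first assertion
follows by expanding the coupons in bases. For the second, take $g$ to be a
suitable dual basis vector. \done

From now on the scalars are $K$, with valuation ring $\cO$. Every
finite-dimensional normed $K$-space has an orthonormal basis. Whenever
$\cN\in\{\cC,\cV\}$ carries norms, we put
\[
\|f\|^*=\sup\{|\tr(gf)|:g\in\cN,\ \|g\|\leq1\},\qquad
a_{\cN}=\sup_{f\neq0}\|f\|/\|f\|^* .
\]

The constants in Proposition \ref{coarse} count coupons, but they do not depend
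on the number of strands or crossings. This allows us to remove them by using
$n$-vertices.

\begin{thm}\label{norm}
There are norms on the morphism spaces of $\cC$ such that
$\|fg\|\leq\|f\|\|g\|$, $\|f\otimes g\|=\|f\|\|g\|$, tangles have norm at most
$1$, and $a_{\cC}<\infty$.
\end{thm}

\pf Let $L$ be the $D(H)$-module coinduced from the trivial $H$-module, so that
there is a natural isomorphism $x\mapsto\hat x$ from $\cC(W,\one)$ to $\cB(W,L)$.
Tensor product makes $L$ an algebra:
$\widehat{x\otimes y}=\mu(\hat x\otimes\hat y)$. Let $\epsilon:L\to\one$ split
its unit. Naturality of the braiding gives
\begin{equation}\label{absorb}
(y\otimes x)\sigma=x\otimes y .
\end{equation}
In other words, the iterated products of $L$ absorb braidings, like the
$n$-vertices of \cite{Y}.

Put $N(x)=N(\hat x)$, and write $\lesssim$ for inequality up to a constant
independent of all words and morphisms. For any tangle $T$ we have
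\[
N(xT)\lesssim N(x),\qquad N(x\otimes y)\lesssim N(x)N(y).
\]
The pairing $\langle x,x'\rangle=(x\otimes x'){\rm coev}$ of $\cC(W,\one)$ with
$\cC(W^*,\one)$ is perfect, so $\epsilon\mu$ identifies $L$ with $L^*$. By
Proposition \ref{coarse}(2), each $x$ therefore has a partner $x'$ with
$N(x')\lesssim1$ and $|\langle x,x'\rangle|=N(x)$. It follows that
\[
N(x)N(y)=|\langle x\otimes y,y'\otimes x'\rangle|\lesssim N(x\otimes y).
\]
Thus $\log N(x^{\otimes n})$ is additive in $n$ up to a bounded error. The limit
\[
\|x\|=\lim_nN(x^{\otimes n})^{1/n}
\]
exists, and $N(x)\lesssim\|x\|\lesssim N(x)$.

By (\ref{absorb}), the factors in a tensor product of $x$'s and $y$'s may be
sorted at the cost of one tangle. Taking $n$-th roots, we get
\[
\|x+y\|\leq\max(\|x\|,\|y\|),\quad\|x\otimes y\|=\|x\|\|y\|,\quad\|xT\|\leq\|x\| .
\]
Define the norm of any $f$ to be that of its bent form $\tilde f$, with target
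$\one$. The bent form of $fg$ is $\tilde f\otimes\tilde g$ composed with a
tangle, and that of $f\otimes g$ is $\tilde f\otimes\tilde g$ composed with a
braid. This proves the first three assertions. The partners $x'$ show that
$a_{\cC}<\infty$. \done

In general a multiplicative norm is not available on $\cV$, and we use the
following substitute.

\begin{defin}
A {\em module norm} on $\cN\in\{\cC,\cV\}$ is a family of norms on the spaces
$\cN(W,\one)$ with $\|1_\one\|=1$, $\|x\otimes y\|\leq\|x\|\|y\|$, and
$\|xg\|\leq\|x\|\|g\|_{\cC}$ for $g\in\cC$. It is extended to all morphisms by
bending. It is {\em good} if $a_{\cN}<\infty$ and
\begin{equation}\label{semi}
\sup_{\|s\|\leq1}\|x\otimes s\otimes x\|=\|x\|^2\qquad\mbox{for all }x,
\end{equation}
where $s$ runs over morphisms with target $\one$.
\end{defin}

A module norm is submultiplicative under composition. It satisfies
$\|g\otimes f\|\leq\|g\|_{\cC}\|f\|$ for $g\in\cC$, so left partial traces do not
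increase it. It follows that bending preserves $\|\cdot\|^*$, and that
\[
\|1_V\otimes f\|^*\leq\|f\|^*,\qquad\|gfg'\|^*\leq\|g\|\,\|f\|^*\,\|g'\| .
\]
The norm of Theorem \ref{norm} is a good module norm on $\cC$.

\begin{propo}\label{good}
There is a good module norm on $\cV$.
\end{propo}

\pf We have $\cV(W,\one)=\cC(W,H^*)$, and tensor product corresponds to the
multiplication of $H^*$. The $H$-module $H^*$ is the regular module, which is the
restriction of a color. Let $N'$ be the norm transported from $\cC(W,H^*)$, and
let $M'$ be the norm of the multiplication. Then
\[
\|x\|_0=\inf_{g\in\cC(W,\one)}\max\big(\|g\|,\,M'N'(x-g)\big)
\]
is a module norm. Just as for $L$, the multiplication identifies $H^*$ with its
dual, so $a_{\cC}<\infty$ gives $a_{\cV}<\infty$ for this norm.

Every module norm below $\|\cdot\|_0$ lies above $\|\cdot\|_0^*$, and has finite
$a_{\cV}$. By Zorn's lemma there is a minimal one. If (\ref{semi}) failed for it,
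we could scale $x$ so that $\|x\|>1$ and $\|x\otimes s\otimes x\|\leq1$ whenever
$\|s\|\leq1$. Consider the $\cO$-span of all
\[
(s_0\otimes x\otimes s_1\otimes\cdots\otimes x\otimes s_k)g
\qquad(k\geq0,\ \|s_i\|\leq1,\ \|g\|_{\cC}\leq1).
\]
Pairing off the $x$'s shows that this span is bounded by $\|x\|$. Its gauge is
therefore a module norm, nowhere larger than the minimal one and smaller at $x$.
This is a contradiction. \done

\section{Doubled Vertices, Transfers and Averages}

In this section $\cN$ is $\cC$ or $\cV$ with a good module norm. Put $a=a_{\cN}$,
and fix $\alpha\in K$ with $|\alpha|=1/a$.

For objects $m_0$ and $m$, let $u_i$ be an orthonormal basis of $\cN(m_0,m)$, and
let $u^i\in\cN(m,m_0)$ be the dual basis for the trace. Then $\|u^i\|^*=1$ and
$\|u^i\|\leq a$. Indeed $a$ is the supremum of the tensor norms of the doubled
vertices $\sum u_i\otimes u^i$, and by bending it suffices to take $m_0=\one$.

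\begin{defin}
The {\em transfer} of $h\in\cN(Um_0,U'm_0)$ is the family
\[
T(h)_m=\sum_i(1_{U'}\otimes u_i)\,h\,(1_U\otimes u^i)\ \in\ \cN(Um,U'm).
\]
\end{defin}

It is natural in $m$, and
\begin{equation}\label{tbound}
\|T(h)_m\|\leq a\|h\|,\qquad\|T(h)_m\|^*\leq\|h\| .
\end{equation}
Bending $\cN(m_0,Vm)$ to $\cN(V^*m_0,m)$ shows that
\begin{equation}\label{shift}
T(h)_{Vm}=T(h^V)_m,\qquad
h^V=(1_{U'}\otimes{\rm coev}\otimes1)\,h\,(1_U\otimes{\rm ev}\otimes1),
\end{equation}
where $h^V:UV(V^*m_0)\to U'V(V^*m_0)$.

Let $R$ be the regular module if $\cN=\cC$, and $\one$ if $\cN=\cV$. Each simple
summand occurs in $R$ with multiplicity equal to its dimension, so $T(1_R)$ is
the identity.

Let $\cE(U,U')$ be the finite-dimensional space of natural transformations
$Um\to U'm$ on $\cN$, with the supremum norm. This norm is finite, since
$\tau=T(\tau_R)$. Put
\[
\cI(U,U')=\{T(h):m_0\mbox{ arbitrary},\ \|h\|\leq1/a\}.
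\]
This is an $\cO$-submodule of the unit ball, and $\alpha\cdot1\in\cI(U,U)$.
Moreover $\cI$ is closed under composition with natural transformations of norm
at most $1$, under $\tau_m\mapsto1_V\otimes\tau_m$, and, by (\ref{shift}), under
$\tau_m\mapsto\tau_{Vm}$. We aim to show that $\cI$ contains morphisms of $\cB$ of
norm nearly $1$.

Let $\cS=\bigoplus_W\cN(W,\one)$ and $\cS'=\bigoplus_W\cN(\one,W)$, summed over
words. These are normed algebras under $\otimes$, and bending identifies $\cS'$
with $\cS^{\rm op}$.

\begin{lemma}\label{tensor}
Let $z\in\cS'\otimes\cS$ and $\beta<1$. There are homogeneous $s'\in\cS'$ and
$s\in\cS$ of norm at most $1$ with $\|z(s'\otimes s)z\|\geq\beta\|z\|^2$.
\end{lemma}

\pf Equation (\ref{semi}) also holds for inhomogeneous $x\in\cS$. To see this,
choose among the components of largest norm one, $x_W$, with $W$ longest. For $s$
of degree $V$, the component of $xsx$ in degree $WVW$ is $x_Wsx_W$ plus terms
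involving a longer component of $x$. Those terms have norm at most a fixed
number smaller than $\|x\|^2$.

Fix a non-principal ultrafilter. For a normed space $E$, let $\bar E$ consist of
the sequences with $\lim\|x_j\|\leq1$, modulo those with $\lim\|x_j\|<1$. Then
$\bar K$ is an algebraically closed field, and by (\ref{semi}) the
$\bar K$-algebras $\bar\cS$ and $\bar\cS'$ are semiprime.

Over an algebraically closed field a tensor product of prime algebras is prime
\cite{Be}. A semiprime algebra is a subdirect product of prime algebras, so
$\bar\cS'\otimes_{\bar K}\bar\cS$ is semiprime. It embeds in
$\overline{\cS'\otimes\cS}$, because linearly independent classes have
asymptotically orthonormal representatives.

Scale $z$ to norm $1$. Then $\bar z(\bar s'\otimes\bar s)\bar z\neq0$ for some
$\bar s'$ and $\bar s$. Pass to representatives, and then to suitable homogeneous
components. \done

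\begin{lemma}\label{eigen}
For each $\beta<1$ there are an object $U$ and $\tau\in\cI(U,U)$ with an
eigenvalue of absolute value at least $\beta$.
\end{lemma}

\pf Consider the functors $\Pi_{m_0,m_1}(m)=\cN(m_0,m)\otimes m_1$, where the
right side is a sum of copies of $m_1$ indexed by an orthonormal basis. By
Yoneda's lemma, a natural map $\psi:\Pi_{m_0,m_1}(m)\to U'm$ of norm at most $1$
is given by some $\psi_0:m_1\to U'm_0$ of norm at most $1$. In the other
direction, each $\phi_0:Um_0\to m_1$ of norm at most $1/a$ gives a natural map
\[
\phi=\sum_iu_i\otimes\phi_0(1_U\otimes u^i):\ Um\to\Pi_{m_0,m_1}(m)
\]
of norm at most $1$, which we call {\em basic}. Observe that
$\psi\phi=T(\psi_0\phi_0)\in\cI$.

An element $s'\otimes s$ of $\cN(\one,V_1)\otimes\cN(V_2,\one)$ defines natural maps
\[
\Pi_{W_1V_1,W_2V_2}\to\Pi_{W_1,W_2},
\]
by precomposing with $1\otimes s'$ in the first factor and applying
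$1\otimes s$ in the second. Composition of these maps corresponds to
multiplication in $\cS'\otimes\cS$.

Let $z=\alpha\sum e_j\otimes e^j$, where $\sum e_j\otimes e^j$ is the doubled
vertex of $\cN(\one,V)$. We claim that the map defined by $z$ factors as
$\phi\psi$ through $U=W_2W_1^*$, with $\phi$ basic and $\|\psi\|\leq1$. Take
$\psi_0=1_{W_2}\otimes{\rm coev}\otimes1_V$ and
$\phi_0=\alpha(1_{W_2}\otimes{\rm ev})$. For $u:W_1V\to m$ the composite is
\[
\alpha\sum_iu_i\otimes\big(1_{W_2}\otimes\tr_{W_1}(u^iu)\big)
=\alpha\sum_ju(1_{W_1}\otimes e_j)\otimes(1_{W_2}\otimes e^j),
\]
as one sees by expanding the left partial trace $\tr_{W_1}(u^iu)$ in the basis
$e^j$. This proves the claim.

Choose a word $V$ with $\|z\|\geq\beta$. By repeated use of Lemma \ref{tensor},
for each power of two $k$ there is a product $P$ of $k$ copies of $z$,
separated by homogeneous elements of norm at most $1$, with
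$\|P\|\geq\beta^{2k}$. Regard $P$ as a map $\Pi_{W_1,W_2}\to\Pi_{\one,\one}$. Two
dual basis vectors, each multiplied by $\alpha$, give a map of norm at most $1$
in the opposite direction, such that the composite on $\Pi_{\one,\one}$ is a
scalar $\lambda$ with $|\lambda|\geq a^{-2}\beta^{2k}$.

This cycle of maps passes through $k$ words $U_1,\ldots,U_k$, and each segment
from one word to the next lies in $\cI$. The segments are the entries of a
cyclic block matrix $\tau\in\cI(U,U)$, with $U=\bigoplus U_j$, and $\lambda$ is
an eigenvalue of $\tau^k$. For large $k$ we have $|\lambda|^{1/k}\geq\beta^3$.
Since $\beta$ was arbitrary, the lemma follows. \done

The dimension count in the next proof is modelled on Etingof and Ostrik's proof
\cite{EO} that surjective tensor functors preserve projectives.

\begin{thm}\label{local}
For each $\rho>1$ there are $\pi\in\cB(W,\one)$ and $h\in\cN(Wm_0,m_0)$ with
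\[
\|\pi\|_{\cC}=1,\qquad\|h\|\leq\rho/a,\qquad T(h)_m=\pi\otimes1_m\ \mbox{ for all }m.
\]
\end{thm}

\pf Let $Y$ be the sum of the simple $D(H)$-modules. Take $U$ and $\tau$ from
Lemma \ref{eigen}, and add to $U$ a summand $Y$ on which $\tau=0$.

On the idempotent completion of $\cN$, the functor $m\mapsto Um$ is described by
a matrix of positive integers with Perron-Frobenius eigenvalue $\dim U$. Let
$U_0$ be the summand of this functor on which the eigenvalues of $\tau$ have
absolute value less than $\beta$. It is a proper summand, so its matrix has
strictly smaller spectral radius.

Put $D=\dim\cE(Y,U^n)$ and $b=\dim\cB(Y,U^n)$. Both lie between positive
multiples of $(\dim U)^n$, with constants independent of $U$ and $n$. Hence
$b\geq\gamma D$ for some $\gamma>0$ depending only on $H$, while
$\dim\cE(Y,U_0^n)=o(D)$ as $n\to\infty$.

Let $\tau_j\in\cI(U^n,U^n)$ be $\tau$ acting in the $j$-th place. These commute,
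by naturality. Since the residue field is infinite, we may choose units $c_j$ so
that each eigenvalue of
\[
\Xi=c_0\alpha+\sum_jc_j\tau_j\ \in\ \cI(U^n,U^n)
\]
has the absolute value of its largest term. On $\cE(Y,U^n)$ all eigenvalues of
$\Xi$ then have absolute value at least $1/a$, and all but $o(D)$ have absolute
value at least $\beta$. So $|\det\Xi|\geq\beta^{2D}$ for large $n$.

Choose orthonormal bases of $\cE(Y,U^n)$ with $\Xi y_j=t_jx_j$ and
$1\geq|t_1|\geq\cdots\geq|t_D|$. Then $|t_{D-b+1}|^b\geq\beta^{2D}$, so
$|t_{D-b+1}|\geq\beta^{2/\gamma}$. The span of $x_1,\ldots,x_{D-b+1}$ contains
some non-zero $f\in\cB(Y,U^n)$, and $f=\Xi y$ with
$\|y\|\leq\beta^{-2/\gamma}\|f\|_{\cC}$. Thus $f$ is the transfer of a morphism of
norm at most $\beta^{-2/\gamma}\|f\|_{\cC}/a$. Take $\beta$ with
$\beta^{-2/\gamma}\leq\rho$, bend $f$, and rescale. \done

For $f\in\cN(Um,U'm)$ define its {\em closure} $\ell(f)\in\cC(U,U')$ by
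\[
\tr(g\,\ell(f))=\tr((g\otimes1_m)f)\qquad\mbox{for all }g\in\cC(U',U).
\]
Closure commutes with composition by morphisms of $\cC$ and with $1_V\otimes-$.
It is cyclic for morphisms of $\cN$ on the strand $m$. Closing $Vm$ is the same as
closing $m$ and then taking the partial trace over $V$.

Fix $\pi$ and $h$ as in Theorem \ref{local}. Cyclicity and $T(1_R)=1$ give
\begin{equation}\label{dimR}
\ell(h)=\ell(T(h)_R)=\dim R\cdot\pi .
\end{equation}
By Theorem \ref{norm} and (\ref{tbound}),
\[
\|\ell(f)\|=\|\ell(\pi\otimes f)\|\leq a_{\cC}\|\pi\otimes f\|^*
\leq a_{\cC}\|h\|\|f\| .
\]
Letting $\rho\to1$, we find that $\ell$ has norm at most $a_{\cC}/a$.

\begin{defin}
A family $\tau_m\in\cN(Um,U'm)$ is {\em $\epsilon$-natural} if
\[
\|\tau_{m'}(1\otimes f)-(1\otimes f)\tau_m\|\leq\epsilon\|f\|
\qquad\mbox{for all }f\in\cN(m,m').
\]
The {\em average} of a family is
$A(\tau)=\ell(\tau_{m_0}(1_U\otimes h))\in\cC(UW,U')$.
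\end{defin}

For any family we have
\begin{equation}\label{abound}
\|A(\tau)\|\leq\rho\,a_{\cC}\,a^{-2}\|\tau_{m_0}\| .
\end{equation}
The next statement is a handle-slide with an error term.

\begin{propo}\label{slide}
Let $\tau$ be $\epsilon$-natural, and put $\tau^V_m=\tau_{Vm}$. Then, as maps
$UWVW\to U'V$,
\[
\big\|A(\tau^V)(1_U\otimes\pi\otimes1_{VW})-A(\tau)\otimes1_V\otimes\pi\big\|
\leq\rho^2a_{\cC}\,a^{-2}\epsilon .
\]
\end{propo}

\pf The first term is the closure of
$\tau_{Vm_0}(1_U\otimes\pi\otimes1_{Vm_0})(1_{UWV}\otimes h)$. Substitute
$\pi\otimes1_{Vm_0}=\sum u_ih(1_W\otimes u^i)$ and move $\tau$ past the $u_i$. The
error is at most $(a_{\cC}/a)\cdot\epsilon\cdot a\|h\|^2$, which is within the
stated bound.

With $F=\tau_{m_0}(1_U\otimes h)$, what remains is
$\ell(T(F)_{Vm_0}(1\otimes h))$. Apply (\ref{shift}), and then use cyclicity to
move the doubled vertex from $F^V$ onto $h$. This gives
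\[
\ell\big(T(F^V)_{m_0}(1\otimes h)\big)
=\ell\big(F^V(1\otimes T(h)_{V^*m_0})\big)=\ell(F^V)\otimes\pi .
\]
Finally $\ell(F^V)=\ell(F)\otimes1_V$, by the zigzag identity. \done

An average has an extra input $W$, which we call its {\em tail}. Taking $V=\one$
shows that the tail is {\em $\delta$-loose}, for
$\delta=\rho^2a_{\cC}a^{-2}\epsilon$, in the sense that $g=A(\tau)$ satisfies
\[
\|g\otimes\pi-g(1_U\otimes\pi\otimes1_W)\|\leq\delta .
\]
We draw diagrams in a half-space. Coupons in $\cC$ lie on the boundary plane, so
that strands may pass over them but not under them. Coupons in $\cB$ may leave
the plane.

\begin{lemma}\label{tail}
Suppose a diagram contains a coupon with a $\delta$-loose tail, and its other
coupons have norm at most $1$. Up to an error of norm at most $\delta$, its value
does not depend on the framed path along which the tail is led to a given input.
\end{lemma}

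\pf Braidings are isometries, so we may suppose that input is the rightmost. Let
$v$ and $v'$ be the values for two paths. Replace the coupon $g$ by
$g\otimes\pi-g(1\otimes\pi\otimes1)$, and lead its two $W$-strands along the two
paths to adjacent inputs. Since $\pi\in\cB$, a strand ending in $\pi$ can be
retracted to its input. Hence
$\|v\otimes\pi-v'(1\otimes\pi\otimes1)\|\leq\delta$. The same inequality holds
with $v'$ in place of $v$. Therefore
$\|v-v'\|=\|(v-v')\otimes\pi\|\leq\delta$. \done

Up to such errors, then, a coupon with loose tails obeys the graphical calculus
of a morphism of $\cC$. We shall omit tails from the notation, and a term which
lacks a tail is understood to be tensored with the corresponding $\pi$. This does
not change its norm. With this convention Proposition \ref{slide} reads
$A(\tau^V)\approx A(\tau)\otimes1_V$.

\section{Exponents of Semisimple Hopf Algebras}

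We begin with a form of Fontaine's computation \cite{F} of the differentials of
roots of unity.

\begin{lemma}\label{font}
There is a map $\partial:\cO\to K$, with $\partial0=0$, which is a derivation
modulo $\cO$ and has the following property. If $\zeta$ is a root of unity whose
order is exactly divisible by $p^k$, with $k\geq1$, then $\partial\zeta$ is
congruent modulo $\cO$ to an element of absolute value $p^{k-1/(p-1)}$.
\end{lemma}

\pf Let $\mathbb A$ be the ring of Witt vectors of the tilt of $\cO$, and let
$e=(1,\zeta_p,\zeta_{p^2},\ldots)$. The canonical surjection $\mathbb A\to\cO$
has kernel generated by the non-zero-divisor $\xi=([e]-1)/([e^{1/p}]-1)$
\cite[\S3]{BMS}. So $(\mathbb A/\xi^2)[1/p]$ is a square-zero extension of $K$ by
$K\xi$. Since $K$ is formally smooth over $\mathbb Q$, this extension has a ring
section $\iota$.

Choose a lift $\tilde x\in\mathbb A$ of each $x\in\cO$, and put
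$\tilde x-\iota(x)=\partial x\cdot\xi$. Modulo $\cO$ this is independent of the
lift, and it is a derivation.

Write $[e^{1/p^k}]=\iota(\zeta_{p^k})(1+y\xi)$. Raising to the power $p^k$ gives
$p^ky=\zeta_p-1$, so $|y|=p^{k-1/(p-1)}$. The general $\zeta$ is a power of
$\zeta_{p^k}$ with exponent prime to $p$, times a root of unity of order prime to
$p$, and the derivation kills the latter. \done

Fix $\rho>1$. Let $A_{\cV}$ and $A_{\cC}$ be the averages of the previous section
for the two categories. The next proposition is where the forgetful functor to
vector spaces is used.

\begin{propo}\label{deriv}
To each $\phi\in\cC(U,U')$ of norm at most $1$ one can assign a coupon
$D\phi:U\to U'$ of $\cC$ with a $\rho^2a_{\cC}$-loose tail, so that, up to errors
of norm at most $\rho^2a_{\cC}$,
\[
D(\phi\psi)\approx D\phi\,\psi+\phi\,D\psi,\qquad
D(\lambda\phi)\approx\partial\lambda\,\phi+\lambda\,D\phi\quad(\lambda\in\cO),
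\]
\[
D(1_V\otimes\phi)\approx1_V\otimes D\phi,\qquad
D(\phi\otimes1_V)\approx D\phi\otimes1_V .
\]
\end{propo}

\pf Put $a=a_{\cV}$, and abbreviate $1_V\otimes f$ to $Vf$. For each word $m$
choose an orthonormal basis $e_i$ of $\cV(\one,m)$, with dual basis $e^i$. Direct
sums are treated blockwise. We have $\sum e_ie^i=1_m$.

A morphism $f\in\cV(m,m')$ of norm at most $1$ has matrix entries
$f_{ji}\in\cO$, and we put
\[
\nabla f=\sum\partial(f_{ji})\,e'_je^i .
\]
Since $\|e'_je^i\|\leq a$, the operation $\nabla$ is additive, and satisfies the
Leibniz rules for composition and for scalars, up to errors of norm at most $a$.

For a color $V$ let $\delta f=\nabla(Vf)-V\nabla f$. Up to errors of norm at most
$a$, this is an $\cO$-linear derivation. Put
$\Gamma_{V,m}=\sum_i\delta(e_i)\,Ve^i$. Evaluate $\sum_i\delta(fe_i)\,Ve^i$ first by
the Leibniz rule and then by linearity. The result is
\begin{equation}\label{gamma}
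\nabla(Vf)\approx V\nabla f+\Gamma_{V,m'}\,Vf-Vf\,\Gamma_{V,m},
\end{equation}
with error at most $a^2$. Extend $\Gamma$ to words by
$\Gamma_{UV,m}=\Gamma_{U,Vm}+U\Gamma_{V,m}$. Then (\ref{gamma}) holds for all
objects $V$, and the ultrametric inequality keeps the error at most $a^2$.

Now for $\phi\in\cC(U,U')$ write $\phi_m=\phi\otimes1_m$, and define
\[
\dot\phi_m=\nabla\phi_m-\Gamma_{U',m}\phi_m+\phi_m\Gamma_{U,m}.
\]
Apply $\nabla$ to the identity $\phi_{m'}\,Uf=U'f\,\phi_m$ and use (\ref{gamma}).
The terms in $\nabla f$ cancel, and what is left says that $\dot\phi$ is
$a^2$-natural.

The Leibniz rules for $\nabla$ pass to $\dot\phi$. Equation (\ref{gamma}) gives
$(1_V\otimes\phi)^{\textstyle\cdot}_m\approx V\dot\phi_m$, with error at most
$a^2$, and the recursion for $\Gamma$ gives
$(\phi\otimes1_V)^{\textstyle\cdot}_m=\dot\phi_{Vm}$ exactly.

Set $D\phi=A_{\cV}(\dot\phi)$. By (\ref{abound}) and Proposition \ref{slide},
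errors of norm at most $a^2$ become errors of norm at most $\rho^2a_{\cC}$. By
(\ref{dimR}) with $R=\one$, the average of the family $\phi_m$ is $\phi$. The four
rules follow. \done

A second average cancels $a_{\cC}$ and brings in the dimension of $H$.

\begin{propo}\label{bound}
If $\zeta$ is an eigenvalue of a double braiding, then
$|\partial\zeta|\leq1/|d|$.
\end{propo}

\pf Fix a color $Z$, and put $t_m=\sigma_{Z,m}^{-1}\,D\sigma_{Z,m}$, with its tail
led to the left. For $f\in\cC(m,m')$ of norm at most $1$, apply $D$ to
\[
\sigma_{Z,m'}(1\otimes f)=(f\otimes1)\sigma_{Z,m}.
\]
The two terms in $Df$ cancel by Lemma \ref{tail}, so the family $t$ is
$\rho^2a_{\cC}$-natural on $\cC$. Applying $D$ to the hexagon identity gives, with
the same error,
\begin{equation}\label{hex}
t_{Vm}\approx t_V\otimes1_m+
(\sigma_{Z,V}^{-1}\otimes1_m)(1_V\otimes t_m)(\sigma_{Z,V}\otimes1_m).
\end{equation}

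For $\cN=\cC$ we have $\dim R=d$. So (\ref{dimR}) shows that $d^{-1}A_{\cC}$ takes
any family $\phi\otimes1_m$ to $\phi$. It also shows that $|d|\leq\rho/a_{\cC}$.

From now on $\approx$ allows errors of norm at most $\rho^4/|d|$. By the last
inequality this includes the errors allowed so far. By (\ref{abound}) and
Proposition \ref{slide}, it includes what those errors become under
$d^{-1}A_{\cC}$. Both tails of $\xi_Z=d^{-1}A_{\cC}(t)$ are loose to this
accuracy. Averaging (\ref{hex}) over $m$ yields
\begin{equation}\label{inner}
D\sigma_{Z,V}\approx\sigma_{Z,V}(\xi_Z\otimes1_V)-(1_V\otimes\xi_Z)\sigma_{Z,V}.
\end{equation}

Extend $\xi$ to words by $\xi_{UV}=\xi_U\otimes1+1\otimes\xi_V$, and put
\[
D'\phi=D\phi+\xi_{U'}\phi-\phi\,\xi_U .
\]
Then $D'$ obeys the four rules of Proposition \ref{deriv}. Since $\xi_V$ is a
coupon of $\cC$, it passes under the crossing $\sigma_{Z,V}$. So (\ref{inner})
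says that $D'\sigma_{Z,V}\approx0$, and hence $D'\sigma_{U,V}\approx0$ for all
words $U$ and $V$.

Choose simple colors $Z,Z_1,Z_2$ and $f\in\cB(Z,U)$ of norm $1$, where
$U=Z_1Z_2$, such that the double braiding $\Theta$ of $Z_1$ and $Z_2$ satisfies
$\Theta f=\zeta f$. Here $\Theta=\theta_U/\theta_{Z_1}\theta_{Z_2}$ and
$\zeta=\theta_Z/\theta_{Z_1}\theta_{Z_2}$. Put $g=D'f$. Applying $D'$ to
$\sigma_{U,V}(f\otimes1)=(1\otimes f)\sigma_{Z,V}$ gives
\[
\sigma_{U,V}(g\otimes1)\approx(1\otimes g)\sigma_{Z,V}.
\]
Write $\tr_2$ for the right partial trace. We use this relation, then cyclicity,
and then the fact that $g$ passes under a crossing, to get
\begin{align*}
\theta_Ug&\approx\tr_2\big(\sigma_{U,U}(g\otimes1)\big)
\approx\tr_2\big((1\otimes g)\sigma_{Z,U}\big)\\
&\approx\tr_2\big(\sigma_{Z,U}(1\otimes g)\big)
\approx\tr_2\big((g\otimes1)\sigma_{Z,Z}\big)\approx g\,\theta_Z .
\end{align*}
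Thus $\Theta g\approx\zeta g$.

On the other hand, applying $D'$ to $\Theta f=\zeta f$ gives
$\Theta g\approx\partial\zeta\,f+\zeta g$. So $\partial\zeta\,f\approx0$, that is,
$|\partial\zeta|\leq\rho^4/|d|$. Let $\rho\to1$. \done

\noindent{\bf proof of Theorem \ref{main}:} Let $p^k$, with $k\geq1$, and $p^v$ be
the exact powers of $p$ dividing $\exp H$ and $d$. Some eigenvalue of a double
braiding has order exactly divisible by $p^k$. Lemma \ref{font} and Proposition
\ref{bound} give
\[
k-\frac1{p-1}\leq v .
\]
So $k\leq v$ if $p$ is odd, and $k\leq v+1$ if $p=2$. \done

\begin{cor}
Let $H$ be a semisimple and cosemisimple Hopf algebra over any field. Then
$\exp H$ divides $2\dim H$. If $\dim H$ is odd, then $\exp H$ divides $\dim H$.
\end{cor}

\pf After extending the field, $H$ lifts to a semisimple Hopf algebra in
characteristic zero \cite[Theorem 2.1]{EG2}, and $\exp H$ divides the exponent of
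the lift. In odd dimension the latter is odd, since it divides $(\dim H)^3$. \done

\section{Conclusions}

We have shown that $\theta_Z^{\dim H}=\pm1$ for every simple $D(H)$-module $Z$.
What remains of Kashaev-independent interest here is only the sign, which
Kashina's conjecture predicts to be $+1$. Our argument cannot determine it,
because every derivation vanishes on $-1$. The loss arises solely in passing from
Proposition \ref{bound}, which holds equally for $p=2$, to the order of $\zeta$.
It would be worthwhile to look for a refinement of Proposition \ref{deriv} in
which $\partial$ is replaced by an operation that detects this sign.

\end{document}
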